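\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A.1}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\title{\Large\bf Negatively curved bundles that are not topologically trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove, in every fiber dimension $n\geq 6$, the conjecture of Farrell and Ontaneda that negatively curved bundles over simply connected finite complexes are topologically trivial. The counterexamples have base $S^{n-3}$, a closed hyperbolic manifold $M$ as fiber, curvatures arbitrarily close to $-1$, and infinite order in $\pi_{n-3}B\Top(M)$. They come from families of diffeomorphisms of the boundary of a genus two handlebody that do not extend to families of homeomorphisms of the handlebody.
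\end{abstract}

\section{Introduction and statement of results}

This paper concerns the question whether negative curvature along the fibers forces a bundle of closed manifolds to be topologically a product. By a \textit{smooth bundle} $M\to E\to B$ we mean a bundle with structure group $\Diff(M)$, where $M$ is a closed smooth manifold. It is \textit{negatively curved} if its fibers $M_b$ are given Riemannian metrics of negative sectional curvature that depend continuously on $b$ in the $C^\infty$ topology. It is \textit{topologically trivial} if there is a homeomorphism $E\to B\times M$ over $B$. The following conjecture is recorded in \cite[Conjecture 1.1]{FG} and \cite[Conjecture 1]{BFJ16}.

\begin{conjecture}[Farrell--Ontaneda]
A negatively curved bundle whose base is a simply connected finite simplicial complex is topologically trivial.
\end{conjecture}

Several results support it. Under its hypotheses, Farrell and Gogolev \cite{FG} proved that the associated bundles whose fibers are the unit tangent bundle and the $2$-frame bundle of $M$ are topologically trivial. Bustamante, Farrell and Jiang \cite{BFJ16} proved the same for the associated bundle with fiber $TM$ when $\dim M\neq 3$, and showed that the rational tautological classes vanish in positive degrees. The conjecture can also be verified in certain cases where the base is a sphere of dimension much smaller than that of the fiber \cite[Remark 1.2]{FG}.

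The smooth analogue of the conjecture is false \cite{FO09}, and a negatively curved bundle over a sphere can even have infinite order as a smooth bundle \cite{BFJ17}. Those examples are built from diffeomorphisms supported in a ball, so the Alexander trick makes them topologically trivial. There are also many topologically nontrivial bundles over spheres whose fiber is a hyperbolic manifold. For instance, Budney and Gabai \cite{BG23} showed that $\pi_{n-3}B\Top(M)$ is infinitely generated for closed hyperbolic $M^n$, $n\geq 5$, where $\Top(M)$ is the homeomorphism group. Their construction does not provide fiberwise metrics of negative curvature.

Our main result is that fiberwise negative curvature is compatible with topological nontriviality, however tightly the curvature is pinched. Recall that closed arithmetic hyperbolic manifolds of simplest type, namely those defined by quadratic forms, exist in every dimension $n\geq2$.

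\begin{thmA}
Let $M_0$ be a closed arithmetic real hyperbolic manifold of simplest type and of dimension $n\geq 6$. For every $\varepsilon>0$ and every integer $r\geq 1$ there are a finite cover $M$ of $M_0$ and a subgroup $\mathcal A\cong\Z^r$ of $\pi_{n-3}B\Diff(M)$ with the following properties.
\begin{itemize}
\item[a)] Each element of $\mathcal A$ is represented by a smooth bundle $M\to E\to S^{n-3}$ with fiberwise metrics whose sectional curvatures lie in $(-1-\varepsilon,-1+\varepsilon)$.
\item[b)] The homomorphism $\mathcal A\to\pi_{n-3}B\Top(M)$ is injective.
\end{itemize}
\end{thmA}

\begin{corA}
The Farrell--Ontaneda conjecture is false in every fiber dimension $n\geq 6$.
\end{corA}

\begin{rmk}
The theorems of \cite{FG} and \cite{BFJ16} apply to these bundles. So their associated tangent, sphere and $2$-frame bundles are all topologically trivial over $S^{n-3}$, although the bundles themselves are not. Arithmeticity is used only to find a separable Schottky subgroup of rank two in $\pi_1M_0$. Our method does not decide the conjecture for $n=4$ or $n=5$.
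\end{rmk}

The bundles are obtained by cutting a convex handlebody out of $M$ and gluing it back by a family of diffeomorphisms. Let
\[
H=(S^1\times D^{n-1})\,\natural\,(S^1\times D^{n-1}).
\]
We say that a family $\varphi:S^k\to\Diff(\partial H)$ \textit{extends over $H$} if there is a continuous map $\Phi:S^k\to\Top(H)$ with $\Phi_b|_{\partial H}=\varphi_b$ for all $b$. Because $\partial H$ has a collar, this depends only on the homotopy class of $\varphi$. The topological content of Theorem A is the following.

\begin{thmB}
For $n\geq 6$ the group $\pi_{n-3}\Diff(\partial H)$ contains a free abelian subgroup of infinite rank in which no nonzero element extends over $H$.
\end{thmB}

\begin{rmk}
In dimension $n=4$ every diffeomorphism of $\partial H$ extends, by Laudenbach and Po\'enaru \cite{LP}. Boyd, Bregman and Steinebrunner \cite{BBS} proved that $B\Top(H)\to B\Top(\partial H)$ then has a section. By Theorem B there is no such section for $n\geq 6$.
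\end{rmk}

\begin{rmk}
Genus two is needed. For $k\geq 2$, a based family $S^k\to\Diff(S^1\times S^{n-2})$ lifts to homeomorphisms $\varphi_b$ of $\R^{n-1}$ that fix $0$ and commute with a dilation. The maps $(x,t)\mapsto(\varphi_b(x),t)$ of the upper half-space then descend to an extension over $S^1\times D^{n-1}$. So regluing a tube around a closed geodesic in this way gives only topologically trivial bundles.
\end{rmk}

To prove Theorem B we view $\partial H$ as the quotient of the domain of discontinuity of a Schottky group. A family parametrized by $S^{n-3}$ assigns a linking number to each quadruple of limit points. If the family extends over $H$, some of these numbers vanish, because at most one of three collinear points lies between the other two. We then build a family for which one of them is nonzero. It is made from two commuting families, each of which is null-homotopic.

In Section \ref{regluing} we deduce Theorem A from Theorem B. Section \ref{obstruction} contains the obstruction to extending over $H$. Theorem B is proved in Section \ref{construction}, apart from a lemma on families of embedded spheres, whose proof uses different methods and occupies Section \ref{spheres}.

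Throughout, $n\geq 6$ and $m=n-1$. Families of maps are continuous, and families of homeomorphisms are based at the identity. Homology has integer coefficients. We write $\pm$ for signs that depend on orientation conventions and play no role.

\section{Regluing along a convex handlebody}\label{regluing}

The goal of this section is to derive Theorem A from Theorem B. We first fix notation that remains in force through Section \ref{construction}.

Let $\D\subset\R^n$ be the closed unit ball, whose interior is the Poincar\'e model of $\Hy^n$, and let $\Sph=\partial\D$. Let $F$ be a classical Schottky group of rank two consisting of orientation preserving isometries. Denote its limit set by $\Lambda$ and put $\Omega=\Sph\setminus\Lambda$. We take $(\D\setminus\Lambda)/F$ as our model of $H$. Then $Y=\partial H=\Omega/F$ has universal cover $\Omega$. We use two standard facts.
\begin{itemize}
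\item[(S1)] Each $\gamma\neq1$ in $F$ has exactly two fixed points in $\D$, an attracting one $\gamma^+$ and a repelling one $\gamma^-$. Both lie in $\Lambda$. Elements that do not commute have no common fixed point.
\item[(S2)] If $C\subset\D\setminus\Lambda$ is compact, the Euclidean diameter of $\gamma C$ tends to $0$ as $\gamma$ runs through $F$.
\end{itemize}
Consider a based family of homeomorphisms of $Y$ (resp. $H$), parametrized by a disc or a simply connected sphere. It lifts to a based family of homeomorphisms of the universal cover that commute with $F$. By (S2), extension by the identity on $\Lambda$ gives a continuous family of homeomorphisms of $\Sph$ (resp. $\D$). We denote the lifted family by the same letter.

The $1$-neighborhood of the convex core of $\Hy^n/F$ is compact and strictly convex. Smoothing it gives a compact convex neighborhood $V$ of the core with smooth boundary (see for example \cite{PP}). Its preimage $\widetilde V\subset\Hy^n$ is convex. The outward normal geodesics identify $\partial V$ with $Y$ and $H\setminus\Int V$ with $Y\times[0,\infty]$. In these coordinates the hyperbolic metric is
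\begin{equation}\label{metric}
dt^2+e^{2t}\sigma_t,\qquad \sigma_t(v,v)=\tfrac14\left|(1+A)v+e^{-2t}(1-A)v\right|^2,
\end{equation}
where $A\geq0$ is the shape operator of $\partial V$.

Let $M_0$ be as in Theorem A. We choose $F$ inside $\pi_1M_0$, generated by high even powers of two elements that do not commute. Bergeron, Haglund and Wise \cite{BHW} proved that geometrically finite subgroups of arithmetic lattices of simplest type are separable. Hence, by Scott's criterion \cite{Scott}, for every $R>0$ the covering $\Hy^n/F\to M_0$ factors through a finite cover $M$ of $M_0$ in which $V\cup(Y\times[0,R])$ embeds.

Given such an $M$ and a family $\varphi:S^{n-3}\to\Diff(Y)$, put
\[
M_b=V\cup_{\varphi_b}(M\setminus\Int V),
\]
where the point $y$ of $\partial V$ is glued to the point $\varphi_b(y)$ of the outer piece. With the smooth structures given by the normal collars, these are the fibers of a smooth $M$-bundle $E(\varphi)\to S^{n-3}$. It is pulled back by $\varphi$ from the analogous bundle over the identity component of $\Diff(Y)$. Therefore $\varphi\mapsto E(\varphi)$ defines a homomorphism
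\begin{equation}\label{hom}
\pi_{n-3}\Diff(Y)\to\pi_{n-3}B\Diff(M).
\end{equation}

The first lemma is an instance of the warping technique of Farrell and Jones \cite{FJ}.

\begin{lemma}\label{pinching}
Let $\mathcal C\subset\Diff(Y)$ be compact and $\varepsilon>0$. If $R$ is large enough, depending only on $V$, $\mathcal C$ and $\varepsilon$, then for every family $\varphi$ with values in $\mathcal C$ the bundle $E(\varphi)$ has fiberwise metrics with sectional curvatures in $(-1-\varepsilon,-1+\varepsilon)$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi:[0,1]\to[0,1]$ that equals $0$ on $[0,1/3]$ and $1$ on $[2/3,1]$. Keep the hyperbolic metric on both pieces of $M_b$, except on the collar $Y\times[0,R]$ of the outer piece, where we use
\[
dt^2+e^{2t}\rho_t,\qquad \rho_t=(1-\chi(t/R))\,(\varphi_b)_*\sigma_t+\chi(t/R)\,\sigma_t .
\]
This is a smooth metric on $M_b$. It depends continuously on $b$ and is hyperbolic outside $Y\times[R/3,2R/3]$.

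Around a point $(y_0,t_0)$ of this region, use one of finitely many fixed charts of $Y$ and substitute $y=y_0+e^{-t_0}y'$ and $t=t_0+t'$. The metric becomes
\[
dt'^2+e^{2t'}\sum\rho_{ij}\,dy_i'\,dy_j'.
\]
By \eqref{metric} and the compactness of $\mathcal C$, the matrix $(\rho_{ij})$ stays in a compact set of positive definite matrices. Its first and second derivatives with respect to $(y',t')$ are uniformly $O(1/R)$. When $(\rho_{ij})$ is constant the metric has curvature $-1$. So all sectional curvatures are $-1+O(1/R)$.
\end{proof}

For the second lemma we pass to the cover with group $F$ and add its boundary at infinity. Arguments of this kind, with a cyclic group in place of $F$, are used in \cite{FO10} and \cite{BG23}.

\begin{lemma}\label{trivialextends}
If $E(\varphi)$ is topologically trivial, then $\varphi$ extends over $H$.
\end{lemma}

\begin{proof}
Let $\Gamma=\pi_1M\supset F$. The preimage of $V\subset M$ in $\Hy^n$ is the locally finite disjoint union of the convex sets $\gamma\widetilde V$, $\gamma\in\Gamma/F$. Let $X$ be the closure of its complement. The universal cover $\widetilde M_b$ is obtained by gluing each $\gamma\widetilde V$ to $X$ by $\gamma\varphi_b\gamma^{-1}$.

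A trivialization of $E(\varphi)$, normalized to be the identity over the base point, lifts to a family of $\Gamma$-equivariant homeomorphisms $\psi_b:\widetilde M_b\to\Hy^n$. Each of the pieces $X$ and $\gamma\widetilde V$ is a subset of both $\widetilde M_b$ and $\Hy^n$. By compactness, $\psi_b$ moves the points of all these pieces a uniformly bounded hyperbolic distance.

In the Klein model, $\widetilde V\cup\Lambda$ is a compact convex body with boundary $\partial\widetilde V\cup\Lambda$. By (S2), the maps $\varphi_b$ of $\partial\widetilde V$ extend continuously by the identity on $\Lambda$. Coning from an interior point extends them to a family of homeomorphisms $c_b$ of $\widetilde V\cup\Lambda$.

The group $F$ permutes the translates $\gamma\widetilde V\neq\widetilde V$ freely. Indeed, if a nontrivial element of $F$ preserved one of them, its axis would lie both in that translate and in $\widetilde V$. Choose a representative $\gamma_i\widetilde V$ of each orbit and define $\kappa_b:\Hy^n\setminus\Int\widetilde V\to\Hy^n$ by
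\[
\kappa_b=\psi_b\ \text{ on }X,\qquad \kappa_b=\psi_b\circ\gamma c_b^{-1}\gamma^{-1}\ \text{ on }\gamma\widetilde V,\quad\text{for }\gamma\in F\gamma_i .
\]
The two formulas agree on $\gamma\,\partial\widetilde V$, by the definition of the gluing. Now put
\[
\Phi_b=\psi_b\ \text{ on }\widetilde V,\qquad \Phi_b(y,t)=\kappa_b(\varphi_b(y),t)\ \text{ on }\Omega\times[0,\infty).
\]
This is a continuous family of $F$-equivariant homeomorphisms of $\Hy^n$.

We claim that $\kappa_{b_k}(x_k)\to x$ whenever $x_k\to x\in\Omega$, for any sequence $b_k$. Moving points a bounded hyperbolic distance does not change their limit in $\Sph$, so we may ignore $\psi_b$. After passing to a subsequence there are three cases.
\begin{itemize}
\item All $x_k$ lie in $X$. Then there is nothing more to prove.
\item All $x_k$ lie in one translate $\gamma\widetilde V$. Then $x\in\gamma\Lambda$, and the claim holds because $c_b$ fixes $\Lambda$ pointwise.
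\item The $x_k$ lie in pairwise distinct translates. These are convex and leave every compact subset of $\Hy^n$, so their Euclidean diameters tend to $0$.
\end{itemize}
Thus $\Phi_b$ extends to $\Hy^n\cup\Omega$, jointly continuously in $b$, with boundary value $\varphi_b$. It descends to a family of continuous bijections of the compact space $H$, which is the required extension.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
Choose families representing $r$ independent elements of the subgroup in Theorem B, and let $\mathcal C\subset\Diff(Y)$ be the union of their images. Every integral combination of these elements is represented by a family with values in $\mathcal C$. Take $R$ from Lemma \ref{pinching} and choose $M$ accordingly. Let $\mathcal A$ be the image under \eqref{hom} of the group spanned by the $r$ elements. Lemma \ref{pinching} gives a). By Lemma \ref{trivialextends}, no nonzero combination yields a topologically trivial bundle. Hence $\mathcal A\cong\Z^r$ and b) holds.
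\end{proof}

\section{An obstruction to extending over the handlebody}\label{obstruction}

Here we attach integers to a family $\varphi:S^{m-2}\to\Diff(Y)$ and show that some of them vanish when $\varphi$ extends over $H$.

Let $z_1,z_2,w_1,w_2\in\Lambda$ be distinct, and let $\ell$ be a path from $z_1$ to $z_2$ in $\Sph\setminus\{w_1,w_2\}$. Each $\varphi_b$ fixes the four points, so $(b,s)\mapsto\varphi_b(\ell(s))$ defines a map
\[
S^{m-1}\to\Sph\setminus\{w_1,w_2\}\simeq S^{m-1}
\]
on the suspension of $S^{m-2}$. We call it the \textit{track} of $\ell$ and denote its degree by
\[
I_\varphi(z_1,z_2;w_1,w_2)\in\Z .
\]
Up to sign, this is the intersection number of the track with any path from $w_1$ to $w_2$. It does not depend on $\ell$, and it is additive in $[\varphi]\in\pi_{m-2}\Diff(Y)$.

\begin{lemma}\label{vanishing}
Suppose that $\varphi$ extends over $H$ and that all $\varphi_b$ are the identity on a common nonempty open set. Let $u,f_1,f_2\in F$ be such that neither $f_1$ nor $f_2$ commutes with $u$. Assume that $f_1^+=f_2^+$ and that the points $w_i=(u^{-1}f_i)^+$ are distinct. Then
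\[
I_\varphi(u^+,f_1^+;w_1,w_2)=0 .
\]
\end{lemma}

The proof uses the linking of manifolds of collinear triples. This device comes from Budney, Conant, Scannell and Sinha \cite{BCSS}, and it is used by Budney and Gabai \cite{BG19} to detect diffeomorphisms of $S^1\times D^{n-1}$.

\begin{proof}
\textbf{Step 1: A family of actions.}
Let $\Phi$ be an extension of $\varphi$, which we may take to be based. Its lift is a family of homeomorphisms of $\D$ that commute with $F$ and fix $\Lambda$. Their boundary values are supported in a common disc in $\Sph$. By the Alexander trick, the homeomorphisms of $\Sph$ supported in a disc form a contractible group, and $\Top(\D)\to\Top(\Sph)$ is a homotopy equivalence. So the lift extends to a family $\Phi_b\in\Top(\D)$ with $b\in D^{m-1}$.

Let $\Sigma=D^{m-1}/\partial D^{m-1}$, with base point $\ast$. For $\gamma\in F$ and $z\in\Lambda$, the homeomorphism $\gamma_b=\Phi_b\gamma\Phi_b^{-1}$ and the point $z_b=\Phi_b(z)$ depend only on the image of $b$ in $\Sigma$. At $b=\ast$ they are $\gamma$ and $z$. If $\gamma\neq1$, the only fixed points of $\gamma_b$ in $\D$ are $(\gamma^\pm)_b$. Denote by $[z]$ the cycle $b\mapsto(b,z_b)$ in the closed $(2m-1)$-manifold $\Sigma\times\Sph$.

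Two disjoint null-homologous $(m-1)$-cycles in $\Sigma\times\Sph$ have a linking number. Since $H_m(\Sigma\times\D)=0$, it equals the intersection number of any two chains that they bound in $\Sigma\times\D$. We have
\begin{equation}\label{Ilk}
\lk\big([z_2]-[z_1],[w_2]-[w_1]\big)=\pm I_\varphi(z_1,z_2;w_1,w_2).
\end{equation}
To see this, note that the chain $(b,s)\mapsto(b,\Phi_b(\ell(s)))$, $b\in D^{m-1}$, misses $[w_1]$ and $[w_2]$. Up to sign, it is a homology from $[z_2]-[z_1]$ to the track of $\ell$ in $\{\ast\}\times\Sph$. The track bounds a chain in this fiber, and the intersection number of that chain with $[w_2]-[w_1]$ is the degree of the track.

\textbf{Step 2: Collinear triples.}
Let $\Conf_3(\R^n)$ be the space of triples $(x_1,x_2,x_3)$ of distinct points. For $i=1,2$, let $C_i$ consist of the triples in which $x_i$ lies on the Euclidean segment joining the other two points. These are disjoint closed orientable submanifolds of codimension $m$.

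Let $f$ be $f_1$ or $f_2$. By (S1) the six points $u^\pm$, $f^\pm$, $(u^{-1}f)^\pm$ are distinct. For each of these points $z$ put
\[
U_z=\{(b,y)\in\Sigma\times\Sph:\ |y-z_b|\leq\delta\},
\]
where $\delta>0$ is small and is the same for both choices of $f$. Let $\eta(b,y)=\max(0,\delta/2-|y-z_b|)$ on each $U_z$, and $\eta=0$ elsewhere. Write $\bar y=(1-\eta(b,y))y$. Choose a continuous function $\mu:\Sigma\times\Sph\to[0,1]$ that equals $1$ outside $U_{u^+}\cup U_{u^-}$ and vanishes at those points of $U_{u^+}\cup U_{u^-}$ where $\eta>0$. Define
\[
\theta:\Sigma\times\Sph\to\Conf_3(\R^n),\qquad
\theta(b,y)=\big(\bar y,\ u_b(\bar y),\ \mu(b,y)f_b(\bar y)\big).
\]

We check that $\theta$ is well defined and extends over $\Sigma\times\D$. The points $x$, $u_b(x)$, $f_b(x)$ are distinct for every $x\in\D$ other than the six points $z_b$. Taking $x=s\bar y$ with $0\leq s\leq1$ proves both assertions for the map in which $\mu$ is replaced by $1$. On $U_z$ with $z=u^\pm$, the first two points are near $z_b$. The third stays near the segment from $0$ to $f_b(z_b)$, whatever the value of $\mu$, and this segment misses $z_b$. So deforming $1$ to $\mu$ is a homotopy in $\Conf_3(\R^n)$.

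A point of $\Sph$ is never an interior point of a segment in $\D$. Hence $\theta^{-1}(C_1\cup C_2)$ lies in the open set where $\eta>0$. On $U_{f^\pm}$ the points $x_1,x_3$ are close together and $x_2$ is far from them, so $\theta$ misses $C_2$ there. In the same way $\theta$ misses $C_1$ on $U_{(u^{-1}f)^\pm}$. On the part of $U_{u^\pm}$ where $\eta>0$, the map $\theta$ does not depend on $f$.

Replace $\theta$ by a close smooth approximation transverse to $C_1$ and $C_2$. Near the preimage of $C_1\cup C_2$ in $U_{u^\pm}$, use the same approximation for $f_1$ and $f_2$. We obtain $(m-1)$-cycles
\[
\theta^{-1}(C_1)=A_1+A_1',\qquad \theta^{-1}(C_2)=A_2+A_2' .
\]
Here $A_1$ and $A_2$ lie in $U_{u^+}\cup U_{u^-}$ and are independent of $f$. The cycle $A_1'$ lies in $U_{f^+}\cup U_{f^-}$, and $A_2'$ lies in $U_{(u^{-1}f)^+}\cup U_{(u^{-1}f)^-}$. The preimages of $C_1$ and $C_2$ under a transverse extension of $\theta$ are disjoint chains in $\Sigma\times\D$. As $H_{m-1}(\Sigma\times\Sph)\cong H_{m-1}(\Sigma\times\D)$, both cycles are null-homologous, and
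\begin{equation}\label{lkzero}
\lk(A_1+A_1',A_2+A_2')=0 .
\end{equation}

\textbf{Step 3: Local multiplicities.}
Put $(\gamma_1,\gamma_2,\gamma_3)=(1,u,f)$. Let $i\in\{1,2\}$ and $\{i,j,k\}=\{1,2,3\}$, and let $z$ be a fixed point of $\gamma_i^{-1}\gamma_j$. The part of $\theta^{-1}(C_i)$ in the disc bundle $U_z$ is homologous there to a multiple of $[z]$. We claim that the multiplicity is $\pm1$ if $z$ is attracting for $\gamma_i^{-1}\gamma_j$, and $0$ if it is repelling.

The multiplicity is the intersection number with $C_i$ of the restriction of $\theta$ to the fiber of $U_z$ over $\ast$. We compute it with the original formula for $\theta$. Over $\ast$ the action is by M\"obius transformations. On this disc, $x_i$ and $x_j$ are close to $z'=\gamma_i(z)$, while $x_k$ stays in a compact subset of $\D\setminus\{z'\}$ that is independent of $\delta$. The submanifold $C_i$ is cut out by the equation $v=v'$, where
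\[
v=\frac{x_i-x_j}{|x_i-x_j|},\qquad v'=\frac{x_k-x_i}{|x_k-x_i|}.
\]
The vector $v'$ stays in a compact part of the open hemisphere of directions that point into $\D$ at $z'$. On the boundary of the disc, $v$ is nearly tangent to $\Sph$ at $z'$. So the multiplicity is, up to sign, the degree of $v$ over the inward normal at $z'$.

For small $\delta$, the vector $v$ is uniformly close to the direction of $L(\bar y-z)$, where
\[
L=d_z\gamma_i-d_z\gamma_j=d_z\gamma_i\circ\big(1-d_z(\gamma_i^{-1}\gamma_j)\big).
\]
The derivative $d_z(\gamma_i^{-1}\gamma_j)$ is $c$ times an orthogonal map that fixes the normal vector. Here $0<c<1$ in the attracting case and $c>1$ in the repelling case. Thus $L$ is invertible and maps $T_z\Sph$ to $T_{z'}\Sph$. It takes the inward half-space to the inward one if $c<1$, and to the outward one if $c>1$. The direction of $\bar y-z$ covers the inward hemisphere at $z$ with degree $\pm1$. The claim follows.

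\textbf{Step 4: Conclusion.}
By Step 3 we can orient $C_1$ and $C_2$ so that $A_1\sim-[u^+]$ and $A_2\sim-[u^-]$ within $U_{u^+}\cup U_{u^-}$. Take $f=f_i$. Since the total cycles are null-homologous, Step 3 also gives $A_1'\sim[f_1^+]$ and $A_2'\sim[w_i]$, each within its own pair of sets $U_z$. These last two homologies are supported away from the other cycle in \eqref{lkzero}. Therefore
\[
\lk\big(A_1+[f_1^+],\,A_2+[w_i]\big)=0\qquad\text{for } i=1,2.
\]
Subtracting the two equations gives $\lk(A_1+[f_1^+],[w_2]-[w_1])=0$. The second cycle now misses $U_{u^+}\cup U_{u^-}$, so we may replace $A_1$ by $-[u^+]$. The lemma follows from \eqref{Ilk}.
\end{proof}

\section{Families that do not extend}\label{construction}

This section contains the proof of Theorem B. We begin by describing the families from which the examples are assembled.

Write $m=p+q+1$ with $p,q\geq2$. This is where $n\geq6$ is needed. Regard $N=S^1\times\R^{m-1}$ as the complement of the circle $S^1\times\{\infty\}$ in $S^1\times S^{m-1}$. Its universal cover is $\R^m$, with deck group generated by a translation $\tau$. Let $K\subset N$ be an unknotted $q$-sphere lying in a ball, $T$ a closed tubular neighborhood of $K$, and $O\subset\Int T\setminus K$ a closed ball.

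Call a family $\alpha:D^p\to\Diff(N)$, based at a point of $\partial D^p$, \textit{admissible} if
\begin{itemize}
\item all $\alpha_a$ are the identity near $O$ and outside a common compact set, and
\item $\alpha_a$ is the identity near $T$ for $a\in\partial D^p$.
\end{itemize}
Lift $T$ and $\alpha$ to $\R^m$. The formula $(a,y)\mapsto\alpha_a(y)$ defines a map $(D^p/\partial D^p)\times K\to\R^m$, which we call the \textit{sweep} of $K$. It is an $(m-1)$-cycle that misses every ball $\tau^jO$. Let $\omega_j(\alpha)$ be its winding number around $\tau^jO$. Only finitely many of these numbers are nonzero.

\begin{lemma}\label{admissible}
Let $p,q\geq2$. There are admissible families $\alpha$ for which the largest $j$ with $\omega_j(\alpha)\neq0$ is arbitrarily large.
\end{lemma}

We postpone the proof to Section \ref{spheres}. Decompose $S^m=T_1\cup T_2$, where
\[
T_1=S^q\times D^{p+1},\quad K_1=S^q\times0,\qquad T_2=D^{q+1}\times S^p,\quad K_2=0\times S^p .
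\]
Choose balls $O_i\subset\Int T_i\setminus K_i$. Let $Y_1$ and $Y_2$ be copies of $S^1\times S^{m-1}$. Fix a diffeomorphism
\[
Y\cong Y_1\,\#\,S^m\,\#\,Y_2,
\]
where $Y_1$ is attached at $O_2$ and $Y_2$ is attached at $O_1$. Thus $T_i\subset Y_i\#S^m$. For $i=1,2$ consider the subsets
\[
P_i=(Y_i\#S^m)\setminus\Int T_i\ \subset\ Q_i=(Y_i\#S^m)\setminus\Int O_i
\]
of $Y$. The pieces $P_1$ and $P_2$ cover $Y$ and meet only in their common boundary $S^q\times S^p$. The pieces $Q_1$ and $Q_2$ overlap in the \textit{neck} $S^m\setminus\Int(O_1\cup O_2)$. Identify each $Y_i\#S^m$ with $S^1\times S^{m-1}$ in such a way that the ball coming from the summand $S^m$ lies in $N$.

Let $\alpha:D^p\to\Diff(N)$ be admissible for $(T_1,K_1,O_1)$. Let $\beta:D^q\to\Diff(N)$ be admissible for $(T_2,K_2,O_2)$, with the roles of $p$ and $q$ exchanged. Extending by the identity, we regard $\alpha$ and $\beta$ as families in $\Diff(Y)$ supported in $Q_1$ and $Q_2$ respectively. For $a\in\partial D^p$ and $b\in\partial D^q$, the maps $\alpha_a$ and $\beta_b$ are supported in $P_1$ and $P_2$, so they commute. We can therefore define a family $\varphi=\varphi(\alpha,\beta)$ on $\partial(D^p\times D^q)=S^{m-2}$ by
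\begin{equation}\label{bracket}
\varphi_{(a,b)}=
\begin{cases}
\alpha_a^{-1}\circ\beta_b&\text{if } b\in\partial D^q,\\
\beta_b\circ\alpha_a^{-1}&\text{if } a\in\partial D^p.
\end{cases}
\end{equation}

Fix a lift of the neck to $\Omega$, and use it to regard $K_i$ and $\partial O_i$ as subsets of $\Omega$. Let $\widetilde P_i\subset\widetilde Q_i$ be the components over $P_i\subset Q_i$ that meet this lift. Let $g,h\in F$ be the generators of the stabilizers of $\widetilde Q_1,\widetilde Q_2$ that correspond to $\tau$. Then $F=\langle g\rangle\ast\langle h\rangle$. The translates of $\widetilde Q_1$ and $\widetilde Q_2$ correspond to the vertices of the Bass--Serre tree of this splitting, and the translates of the neck correspond to its edges.

\begin{lemma}\label{product}
Let $k,l,l'$ be positive integers with $l\neq l'$. For $\varphi=\varphi(\alpha,\beta)$,
\[
I_\varphi\big(g^+,\,g^k(h^+);\,(h^lg^{-k})^+,\,(h^{l'}g^{-k})^+\big)=\pm\,\omega_k(\alpha)\big(\omega_l(\beta)-\omega_{l'}(\beta)\big).
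\]
\end{lemma}

\begin{proof}
The sphere $\partial O_1$ separates $\Sph$. Let $\Sph_1$ be the closed side that contains $\widetilde Q_1$. It also contains $g^j\widetilde Q_2$ for all $j\neq0$.

We choose two paths. The path $\ell$ comes in from $g^+$ along the line $\R\times\{\infty\}\subset\widetilde P_1$, which is fixed by $\alpha$ and $\beta$. It continues along a compact arc $\ell_0\subset\widetilde P_1$ to the boundary of $g^k\widetilde P_2$. From there on it stays in $g^k\widetilde P_2$, crosses $g^k\partial O_1$ once, and goes out to $g^k(h^+)$ along the line $\R\times\{\infty\}$ of that piece.

The axis of $h^lg^{-k}$ in the tree runs through $\widetilde Q_2$, $h^l\widetilde Q_1$, $h^lg^{-k}\widetilde Q_2$, and so on. Hence $(h^lg^{-k})^+$ is the limit of a periodic ray that leaves $\widetilde Q_2$ through $h^l\partial O_2$ and never returns. The same holds with $l'$ in place of $l$. So there is a path $\ell'$ from $(h^lg^{-k})^+$ to $(h^{l'}g^{-k})^+$ that is disjoint from $\Sph_1$ and meets $\widetilde Q_2$ in a single arc from $h^l\partial O_2$ to $h^{l'}\partial O_2$. We compute the intersection number of the track of $\ell$ with $\ell'$.

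Suppose first that $b\in\partial D^q$. Then $\beta_b$ fixes $\widetilde P_1$ and preserves $g^k\widetilde P_2$, so $\beta_b(\ell)\subset\Sph_1$. Every $\alpha_a$ preserves $\Sph_1$. The first line of \eqref{bracket} therefore contributes nothing.

Now let $a\in\partial D^p$. Then $\alpha_a^{-1}$ fixes $\ell$ outside the interior of $\ell_0$, and every $\beta_b$ keeps that part of $\ell$ inside $\Sph_1$. The arcs $\alpha_a^{-1}(\ell_0)$ have fixed endpoints and form a $p$-cycle $Z$ in $\widetilde P_1$. Since $\beta_b$ fixes $\widetilde P_1$ for $b\in\partial D^q$, the formula $(b,y)\mapsto\beta_b(y)$ defines a map $(D^q/\partial D^q)\times\widetilde P_1\to\Omega$. It induces a homomorphism $\beta_\#:H_p(\widetilde P_1)\to H_{m-1}(\Omega)$, and the number we want is
\begin{equation}\label{reduction}
\pm\,\beta_\#[Z]\cdot\ell' .
\end{equation}

The space $\widetilde P_1$ is the complement in $\R\times S^{m-1}$ of open tubular neighborhoods of the spheres $g^jK_1$. As $2\leq p\leq m-3$, the groups $H_p$ and $H_{p+1}$ of $\R\times S^{m-1}$ vanish. So $H_p(\widetilde P_1)$ is free on the meridians of those spheres, which are the classes $[g^jK_2]$. Write $[Z]=\sum c_j[g^jK_2]$.

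The class $\beta_\#[g^jK_2]$ is represented by the translate under $g^j$ of the sweep of $K_2$, which lies in $g^j\widetilde Q_2$. For $j\neq0$ it misses $\ell'$. For $j=0$ its intersection number with $\ell'$ is $\pm(\omega_l(\beta)-\omega_{l'}(\beta))$. By \eqref{reduction} it remains to show that $c_0=\pm\omega_k(\alpha)$.

Up to sign, $c_0$ is the intersection number of $K_1$ with any chain bounded by $Z$ in $\R\times S^{m-1}$. Prolong $\ell_0$ along $\ell$ to an arc $\ell_1$ that ends on $g^k\partial O_1$. All $\alpha_a$ fix the endpoints of $\ell_1$, so the arcs $\alpha_a^{-1}(\ell_1)$, $a\in D^p$, form such a chain. For $y\in K_1$, the equations $\alpha_a^{-1}(\ell_1(s))=y$ and $\ell_1(s)=\alpha_a(y)$ correspond to each other under the homeomorphism $(a,x)\mapsto(a,\alpha_a(x))$. Hence $\pm c_0$ is the intersection number of $\ell_1$ with the sweep of $K_1$. The arc $\ell_1$ runs from $\R\times\{\infty\}$ to $g^kO_1$, so this number is $\pm\omega_k(\alpha)$.
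\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
By Lemma \ref{admissible}, choose $\beta$ and $l>0$ with $\omega_l(\beta)\neq0$ and $\omega_{l+1}(\beta)=0$. Choose also families $\alpha^1,\alpha^2,\ldots$ and integers $0<k_1<k_2<\cdots$ such that $k_i$ is the largest $j$ with $\omega_j(\alpha^i)\neq0$. Consider a combination
\[
[\varphi]=\sum_{i=1}^s d_i\,[\varphi(\alpha^i,\beta)]\in\pi_{n-3}\Diff(Y),\qquad d_s\neq0 .
\]
It has a representative that is the identity near the circle $S^1\times\{\infty\}$ in $P_1$. Put $u=g^{k_s}$, $f_1=uh^lu^{-1}$ and $f_2=uh^{l+1}u^{-1}$. Neither $f_i$ commutes with $u$, and $f_1^+=f_2^+=u(h^+)$. By additivity and Lemma \ref{product},
\[
I_\varphi\big(u^+,f_1^+;(u^{-1}f_1)^+,(u^{-1}f_2)^+\big)=\pm\,d_s\,\omega_{k_s}(\alpha^s)\,\omega_l(\beta)\neq0 .
\]
So the classes $[\varphi(\alpha^i,\beta)]$ are linearly independent. By Lemma \ref{vanishing}, no nonzero combination of them extends over $H$.
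\end{proof}

\section{Families of embedded spheres}\label{spheres}

It remains to prove Lemma \ref{admissible}. We construct a nontrivial family of embedded discs with fixed boundary that becomes trivial once the boundary is allowed to move. The motion of the boundary is the required family of spheres.

Fix $p,q\geq2$. For $d=0$ and $d=q$ let
\[
W_d=S^1\times\R^p\times\R^{d+1}_+,\qquad \R^{d+1}_+=\R^d\times[0,\infty),
\]
where $S^1=\R/\Z$. Thus $\partial W_q=N$. The universal cover of $W_d$ is a Euclidean half-space, on which $\tau$ is the unit translation in the first coordinate. Let $\nu_0$ and $\nu$ be orthonormal vectors in $\R^p$. Put $N_0=S^1\times D^p$ and $x_0=(0,0)\in N_0$.

Choose a neat arc $\Delta_0\subset W_0$ in the half-plane $\{0\}\times\R\nu_0\times[0,\infty)$ that joins $o=(0,3\nu_0,0)$ to $(x_0,0)$. We require that it be vertical near both ends and meet $N_0\times[0,q+1]$ exactly in $\{x_0\}\times[0,q+1]$. Spinning it gives a neat $(q+1)$-disc
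\[
\Delta_q=\{(x,v)\in(S^1\times\R^p)\times\R^{q+1}_+:\ (x,|v|)\in\Delta_0\}.
\]
Its boundary $K=\partial\Delta_q$ is an unknotted $q$-sphere in $N$ through the point $o$. If $G=[-1,1]^q\times[0,1]$, then $\Delta_q$ meets the box $N_0\times G$ exactly in $\{x_0\}\times G$.

Let $\mathcal D_d$ be the space of neat embeddings $\Delta_d\to W_d$, and $\mathcal S_d$ the space of embeddings $\partial\Delta_d\to\partial W_d$. In both cases the embeddings are required to agree with the inclusion near $o$, and the inclusion is the base point. We lift embeddings to the universal cover so that they fix a chosen lift of $o$. Restriction to the boundary is a fibration $\mathcal D_d\to\mathcal S_d$. Denoting its fiber by $\mathcal K_d$, we have an exact sequence
\begin{equation}\label{sequence}
\pi_p\mathcal S_d\xrightarrow{\ \partial\ }\pi_{p-1}\mathcal K_d\to\pi_{p-1}\mathcal D_d\to\pi_{p-1}\mathcal S_d .
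\end{equation}

For $j\neq0$ we define homomorphisms
\[
\omega_j:\pi_p\mathcal S_d\to\Z,\qquad\lambda_j:\pi_{p-1}\mathcal K_d\to\Z .
\]
The first is the winding number around $\tau^jo$ of the sweep $S^p\times\partial\Delta_d\to\R^{p+d+1}$. To define the second, associate to any family $e_a$ in $\mathcal D_d$ the set
\[
X_j(e)=\{(a,y,y'):\ e_a(y')-\tau^je_a(y)\text{ is a positive multiple of }\nu\}.
\]
It is compact when the parameter space is, because the difference never vanishes. It is empty for the inclusion. At its points $y\neq y'$, and $y,y'$ are not both near $o$, so a small perturbation of $e$ makes the defining condition transverse. Since $\nu$ is parallel to $\partial W_d$, at these points $y\in\partial\Delta_d$ if and only if $y'\in\partial\Delta_d$.

For a generic family $e:S^{p-1}\to\mathcal K_d$, the set $X_j(e)$ is a closed oriented $d$-manifold. It maps to the space $\Conf_2(\Delta_d)$ of pairs $(y,y')$ of distinct points. The inclusion $\Conf_2(\partial\Delta_d)\to\Conf_2(\Delta_d)$ is a homotopy equivalence, and so is the projection $\Conf_2(\partial\Delta_d)\to\partial\Delta_d$ onto $y$. We thus get a class in $H_d(\partial\Delta_d)$, and $\lambda_j(e)$ is its local degree at $o$. For $d=0$ this is the signed count of the points of $X_j(e)$ at which $y$ is nearer to $o$ along the arc than $y'$. A generic homotopy gives a cobordism, so $\lambda_j$ is well defined. It is additive because the inclusion contributes no points.

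\begin{lemma}\label{boundary}
For every $j\neq0$ we have $\lambda_j\circ\partial=\pm\omega_j$.
\end{lemma}

\begin{proof}
Lift a representative of $x\in\pi_p\mathcal S_d$ to a generic family $e:(D^p,\partial D^p)\to(\mathcal D_d,\mathcal K_d)$. Then $X_j(e)$ is a compact oriented $(d+1)$-manifold. Its boundary is the disjoint union of $X_j(e|_{\partial D^p})$ and the set $X'$ of triples with $y,y'\in\partial\Delta_d$. So $\pm\lambda_j(\partial x)$ is the degree at $o$ of the projection $X'\to\partial\Delta_d$ onto $y$. The preimages of a generic point $y$ near $o$ are the intersections of the sweep with the ray from $\tau^jy$ in direction $\nu$. Their signed count is $\pm\omega_j(x)$.
\end{proof}

We next recall a theorem of Dax \cite{Dax}, in the form given in \cite[Theorem 1.1]{Kos}. Let $W$ be an aspherical oriented manifold with boundary, of dimension $s\geq4$, and consider the space of neat arcs in $W$ with given endpoints. Then homotopic arcs are isotopic, and $\pi_{s-3}$ of each component is the free abelian group on $\pi_1W\setminus\{1\}$. The generator corresponding to $\gamma$ is, up to sign, the family of resolutions of an immersed arc with one double point whose loop is $\gamma$.

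We use the following representatives in $W_0$, which has dimension $p+2$. For $J\neq0$ take an immersed arc in the hypersurface $\nu^\perp\subset W_0$, which has dimension $p+1\geq3$. Choose it homotopic to $\Delta_0$ by a homotopy supported in the interior of $N_0\times[1/8,1/4]$. Require that it have a single double point, where two straight branches cross at a right angle. If $y$ and $y'$ are the two preimages of this point, with $y$ nearer to $o$, require that the lifted image of $y'$ be $\tau^J$ times that of $y$. Pushing the branch through $y'$ slightly in each unit direction $a\in S^{p-1}$ normal to both branches gives a family of embedded arcs $k^J_a$. We make it based by an isotopy inside $N_0\times[1/8,1/4]$.

The projection of $k^J_a$ along $\nu$ has a double point only for $a=\pm\nu$. So $X_j(k^J)$ is empty unless $j=\pm J$. The sets $X_J(k^J)$ and $X_{-J}(k^J)$ consist of the single transverse points $(\nu,y,y')$ and $(-\nu,y',y)$ respectively. Thus
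\begin{equation}\label{daxvalues}
\lambda_j(k^J)=\pm\delta_{jJ}.
\end{equation}

The next lemma is a form of the light bulb trick.

\begin{lemma}\label{lightbulb}
The group $\pi_{p-1}\mathcal D_0$ is trivial.
\end{lemma}

\begin{proof}
By Dax's theorem and \eqref{daxvalues}, the $\lambda_j$ define an isomorphism $\pi_{p-1}\mathcal K_0\to\bigoplus_{j\neq0}\Z$. The space $\mathcal S_0$ is $\partial W_0\setminus\{o\}$. Its universal cover $\R^{p+1}\setminus\{\tau^jo:j\in\Z\}$ is homotopy equivalent to a wedge of $p$-spheres, one around each puncture. So the $\omega_j$ define a surjection $\pi_p\mathcal S_0\to\bigoplus_{j\neq0}\Z$. By Lemma \ref{boundary}, the map $\partial$ in \eqref{sequence} is onto. The last map in \eqref{sequence} is trivial, because $\mathcal D_0\to\mathcal S_0$ lifts to this $(p-1)$-connected cover. The lemma follows by exactness.
\end{proof}

To pass from arcs to discs we use the stability theorem for concordance embeddings. For $0\leq i\leq q$ let $\mathcal E_i$ be the space of embeddings
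\[
\{x_0\}\times[-1,1]^i\times[0,1]\to N_0\times[-1,1]^i\times[0,1]
\]
that are neat along the face at height $0$ and agree with the inclusion near all other faces. There are stabilization maps $\mathcal E_i\to\mathcal E_{i+1}$, given by spinning through a half turn around the face at height $0$ \cite[Section 2.2]{GKK}. Goodwillie, Krannich and Kupers \cite[Theorem A]{GKK} proved that stabilization is $(2s-i-5)$-connected for concordance embeddings of a submanifold of handle dimension $i\leq s-3$ in an $s$-manifold. Here $s=p+1+i$, and $2s-i-5=2p+i-3\geq p-1$. Consequently
\begin{equation}\label{stability}
\pi_{p-1}\mathcal E_0\to\pi_{p-1}\mathcal E_q\quad\text{is surjective.}
\end{equation}
Extension by the inclusion outside the box defines maps $\mathcal E_d\to\mathcal D_d$ for $d=0,q$.

\begin{lemma}\label{dies}
The homomorphism $\pi_{p-1}\mathcal E_q\to\pi_{p-1}\mathcal D_q$ is trivial.
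\end{lemma}

\begin{proof}
Without changing their weak homotopy types, we may replace $\mathcal E_0$ and $\mathcal D_0$ by the subspaces of arcs that are vertical and height preserving near their ends. Write such an arc as $e=(e',e'')$, where $e''$ is the height. Its spin is the element of $\mathcal D_q$ given by
\[
(x,r\xi)\mapsto\big(e'(x,r),\,e''(x,r)\,\xi\big),\qquad (x,r)\in\Delta_0,\quad \xi\in\R^{q+1}_+,\quad|\xi|=1 .
\]
On $\mathcal E_0$ this formula is the $q$-fold stabilization. So the composite $\mathcal E_0\to\mathcal E_q\to\mathcal D_q$ factors through $\mathcal D_0$. The lemma follows from \eqref{stability} and Lemma \ref{lightbulb}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{admissible}}]
Let $J>0$ and write $k_a^J(x_0,r)=(x_a(r),\rho_a(r))$ for $1/8\leq r\leq1/4$. Let $\zeta=(0,\ldots,0,1/2)$ be the center of $G$. We spin $k^J$ all the way around $\zeta$, by setting
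\[
\widehat k^J_a(x_0,\zeta+r\xi)=\big(x_a(r),\,\zeta+\rho_a(r)\xi\big),\qquad 1/8\leq r\leq1/4,\quad\xi\in S^q,
\]
and letting $\widehat k^J_a$ be the inclusion outside this spherical shell. This gives a family in $\mathcal K_q$ that comes from $\mathcal E_q$. By Lemma \ref{dies} and \eqref{sequence}, its class is $\partial x^J$ for some $x^J\in\pi_p\mathcal S_q$.

Let $(a,y,y')\in X_j(\widehat k^J)$. At least one of $y,y'$ lies in the shell, since $X_j$ is empty for the inclusion. The two image points in $W_q$ differ only in their $\nu$-coordinate. As $\Delta_q\subset\nu^\perp$ meets the box only in $\{x_0\}\times G$, both $y$ and $y'$ lie in the shell, on the same ray from $\zeta$. Hence
\[
X_j(\widehat k^J)=X_j(k^J)\times S^q,
\]
and this set is cut out transversely because $\rho_a>0$. For $j>0$ it is empty unless $j=J$. For $j=J$ it is the sphere of pairs $(\zeta+r\xi,\zeta+r'\xi)$, $\xi\in S^q$, with fixed radii $r\neq r'$. This sphere generates $H_q(\Conf_2(\Delta_q))$. Lemma \ref{boundary} now gives
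\begin{equation}\label{windings}
\omega_j(x^J)=\pm\delta_{jJ}\qquad\text{for } j,J>0 .
\end{equation}

Next we add normal framings that are standard near $o$. The space of framed embeddings fibers over $\mathcal S_q$ with fiber equivalent to the $q$-fold loop space of $SO(p+1)$. The obstruction to framing a family is therefore a homomorphism
\[
\pi_p\mathcal S_q\to\pi_{p+q-1}SO(p+1),
\]
whose target is finitely generated. So for every $J_0>0$ some combination $x$ of the classes $x^J$, $J\geq J_0$, with coefficients not all zero, lifts to a family of framed embeddings. By \eqref{windings}, $\omega_j(x)\neq0$ for some $j\geq J_0$.

The parametrized tubular neighborhood and isotopy extension theorems now give a based family $\alpha:D^p\to\Diff(N)$ with common compact support, whose restriction to $K$ represents $x$. Moreover $\alpha_a$ is the identity near $o$ for all $a$, and near $K$ for $a\in\partial D^p$. Take $T$ thin and $O$ close to $o$. Then $\alpha$ is admissible, and $\omega_j(\alpha)=\omega_j(x)$ for $j\neq0$. Any two choices of the triple $(T,K,O)$ are related by a compactly supported ambient isotopy, so the lemma holds for every choice.
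\end{proof}

\end{document}
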